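\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Or}{\operatorname{O}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\Trd}{\operatorname{Trd}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Lat}{\mathcal{L}}
\newcommand{\Gs}{\mathbf{G}}

\begin{document}

\title[Cohomology of lattices of types $B$, $C$, $D$]
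{Non-invariant cohomology for all lattices of types $B$, $C$, $D$ in large rank via theta lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected non-compact adjoint real form of type $B_n$, $C_n$ or $D_n$, other than $\SO(p,1)$. For $n$ larger than an absolute constant, we show that every lattice in $G$ has many non-invariant square integrable harmonic forms, in a degree at most eight times the real rank. No passage to a subgroup of finite index is needed. In particular, no compact quotient of the symmetric space by a lattice in $G$, whether manifold or orbifold, has the Betti numbers of the compact dual.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

\subsection{Introduction}
Let $X=G/K$ be an irreducible symmetric space of non-compact type and $X_u$ its compact dual. For a cocompact lattice $\Gamma\subset G$, the invariant forms embed $H^*(X_u,\C)$ in $H^*(\Gamma\backslash X,\C)$. Mumford's fake projective plane \cite{Mumford} shows that this can be the whole cohomology, and raises the question of which $X_u$ have such a fake version. Prasad and Yeung \cite{PY} excluded arithmetic examples for all Hermitian $X$ except those of type $A_n$ with $n\le4$. Emery \cite{Emery} treated arithmetic real hyperbolic manifolds of even dimension greater than four, and Emery and Kim \cite{EK} treated quaternionic hyperbolic manifolds. These arguments compare the Euler characteristic with the volume. They need $\Gamma$ to be torsion free, and they give no information when the Euler characteristic vanishes, as it does for $\SO(p,q)$ with $pq$ odd.

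Non-invariant classes have been constructed from geodesic cycles by Millson and Raghunathan \cite{MR}, from Lefschetz numbers by Rohlfs and Speh \cite{RS}, and from theta series by Borel and Wallach \cite{BW}, Kudla and Millson \cite{KM}, and Li \cite{Li}. The general non-vanishing theorems obtained in this way concern sufficiently small subgroups of a given lattice. At a fixed level, injectivity of the Kudla--Millson lift is known for discriminant kernels of even lattices that satisfy splitting hypotheses; see Bruinier and Funke \cite{BF}, Kiefer and Zuffetti \cite{KZ}, and Metzler and Zuffetti \cite{MZ}.

Here we settle the question in large rank for the real forms of types $B$, $C$ and $D$ other than $\SO(p,1)$. Rational cohomology injects into that of any subgroup of finite index, so the difficulty lies with the maximal lattices. There are infinitely many of these in each $G$. They are defined over fields of unbounded degree, they have arbitrarily many bad primes, and they contain similitudes which are not isometries. We prove a non-vanishing theorem for theta lifts that is uniform in all these data.

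\subsection{Statement of Results}
Throughout, $G$ is a connected simple Lie group with trivial centre whose Lie algebra appears in the following table, and $n$ is the rank of its complexification. The table also defines integers $k$, $r$ and $m$.
\[
\begin{array}{l|c|c|c}
\mathfrak g & k & r & m\\ \hline
\mathfrak{so}(p,q),\quad p\ge q\ge2 & 2 & 2q & 3\\
\mathfrak{sp}(p,q),\quad p\ge q\ge1 & 4 & 8q & 6\\
\mathfrak{sp}(2n,\R) & 4 & 4n-6 & 6\\
\mathfrak{so}^*(2n) & 4 & 4n-10 & 10
\end{array}
\]
For large $n$ every lattice $\Gamma\subset G$ is arithmetic \cite{Margulis,Corlette,GS}. We let $d$ be the degree of its field of definition. We write $\mathcal H^r_0(\Gamma)$ for the space of square integrable harmonic $r$-forms on the orbifold $\Gamma\backslash X$ that are orthogonal to the $G$-invariant forms.

\begin{theorem}[Theorem \ref{main}]\label{intro main}
There are absolute constants $n_0$ and $c>0$ such that, for $n\ge n_0$, every lattice $\Gamma\subset G$ satisfies
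\[
\dim\mathcal H^r_0(\Gamma)\ \ge\ (c\,n^{m})^{d}.
\]
\end{theorem}

The lattice may have torsion, and it need not be cocompact or a congruence subgroup. For compact quotients we obtain the following.

\begin{theorem}[Corollary \ref{fake}]\label{intro fake}
Let $n\ge n_0$ and let $\Gamma\subset G$ be a cocompact lattice. Then
\[
b_r(\Gamma\backslash X)\ \ge\ b_r(X_u)+(c\,n^m)^d .
\]
In particular $\Gamma\backslash X$ does not have the Betti numbers of $X_u$. The first degree $j$ in which the Betti numbers differ satisfies
\[
\rk_\R G\ \le\ j\ \le\ 8\rk_\R G .
\]
For $\mathfrak g=\mathfrak{so}(p,q)$ we have $q\le j\le 2q$.
\end{theorem}

The lower bound on $j$ is the vanishing theorem of Borel--Wallach and Zuckerman \cite[Chapter~V]{BW}. Thus that theorem is sharp up to a constant factor for each individual cocompact lattice.

\begin{remark}
We do not compute $n_0$, and we make no claim for complex Lie groups or for type $A$. In type $A$ there is no bound for $j$ in terms of the real rank. Indeed, by Clozel \cite{Clozel}, congruence ball quotients defined by division algebras of prime degree have non-invariant cohomology only in the middle degree.
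\end{remark}

As in \cite{Li,BF}, we lift cusp forms from a small group $H$ and apply the inner product formula of Rallis \cite{Rallis}. Our cusp forms are Poincar\'e series depending on a point of $H(F\otimes\R)$, where $F$ is the field of definition. The norm of the $\Gamma$-average of the lift is then a sum over a group $\Delta$ of rational similitudes. The main step is to choose the point so that the identity term dominates.

For this we do not evaluate any local integral. The Weil representation defines a length function on $\Delta$, and we convert it into an adelic norm which absorbs all constants arising at the bad primes. We then move the point until this norm is semistable in the sense of Stuhler and Grayson \cite{Stuhler,Grayson}. The product formula gives bounds that depend only on $d$, and an average over nearby points completes the proof.

\section{Preliminaries}

\subsection{The Weil Representation}
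Let $F$ be a totally real field of degree $d$, with adele ring $\A$ and a non-trivial character $\psi$ of $\A/F$. Absolute values are normalised so that the product formula holds.

Let $\W$ be a symplectic space over $F$. We write $\rho$ for the Heisenberg representation on the Schwartz space $\mathcal S=\mathcal S_\infty\otimes\mathcal S_f$, and $\omega$ for the Weil representation of the double cover of $\Sp(\W)(\A)$. The group $\Sp(\W)(F)$ lifts canonically and preserves the theta functional $\Theta\colon\mathcal S\to\C$. Poisson summation gives
\begin{equation}\label{poisson}
\Theta(\Phi)\overline{\Theta(\Phi')}=\sum_{w\in\W}\langle\rho(w)\Phi,\Phi'\rangle .
\end{equation}

\begin{lemma}\label{overlap}
Let $v$ be finite and let $\Lat\subset\W_v$ be a lattice which is self-dual with respect to $\psi_v$. Let $\varphi$ be a unit vector which is an eigenvector of every $\rho(w)$, $w\in\Lat$. Then for $\lambda\in\Sp(\W_v)$ we have
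\[
|\langle\omega(\lambda)\varphi,\varphi\rangle|\le[\Lat:\Lat\cap\lambda\Lat]^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $w$ run over representatives of $\Lat/(\Lat\cap\lambda\Lat)$. The unit vectors $\rho(w)\omega(\lambda)\varphi$ are eigenvectors for $\lambda\Lat$ with distinct systems of eigenvalues, so they are orthogonal. Their inner products with $\varphi$ all have the same absolute value. Now apply Bessel's inequality.
\end{proof}

\subsection{Real Groups}\label{real groups}
Let $D$ be $M_2(\R)$ or the Hamilton quaternions $\mathbb H$, with standard involution $w\mapsto\bar w$. Let $\iota\in D$ be $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, respectively a pure unit quaternion. For $t\in\{1,\iota\}$ consider the form $\sum_j\bar w_jtw'_j$ on the right module $D^k$. We take $k\in\{2,4\}$ if $t=1$, and $k=4$ if $t=\iota$. The isometry group $H_\R$ is as follows.
\[
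\begin{array}{c|cc}
 & D=M_2(\R) & D=\mathbb H\\ \hline
t=1 & \Sp(2k,\R) & \Sp(k)\\
t=\iota & \Or(2k) & \Or^*(2k)
\end{array}
\]
Here $\Sp(k)$ and $\Or(2k)$ are compact.

We give $D^k$ the Euclidean inner product $(w,w')=\sum_j\Trd(w_j^\dagger w_j')$, where $\dagger$ is transposition, respectively conjugation. The reduced trace of our form equals $(w,Jw')$, where $Jw=\iota^{-1}tw\iota$, respectively $Jw=tw$. The map $J$ is orthogonal, satisfies $J^2=\pm1$, and permutes the $D$-submodules. In particular the Euclidean norm is self-dual for the trace form. For $x\in H_\R$ the operator norm satisfies $\|x\|=\|x^{-1}\|\ge1$, and we put
\[
\varepsilon(x)=\min(\|x-1\|,\|x+1\|).
\]

Each $H_\R$ contains $\U(k)$; in the non-compact cases we take this to be the subgroup preserving the Euclidean norm. The space $H_\R^0/\U(k)$ is Hermitian symmetric of complex dimension $k(k+1)/2$ if $t=1$, and $k(k-1)/2$ if $t=\iota$. This will be the number $m$ of the introduction.

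Under $\U(k)$ the standard representation $\C^{2k}$ splits into $\C^k$ and its dual. Let $\alpha(x)$ be the block of $x$ belonging to the first summand. We set $\kappa(x)=|\det\alpha(x)|$ if $H_\R$ is compact, and $\kappa(x)=|\det\alpha(x)|^{-1}$ otherwise. In Cartan coordinates, $\kappa$ is a product of factors $|\cos t_j|$, respectively $(\cosh t_j)^{-1}$. It vanishes on the second component of $\Or(2k)$. Hence $0\le\kappa\le1$, with $\kappa=1$ exactly on $\U(k)$, and
\begin{equation}\label{kappa}
\kappa(x)\le 2\|x\|^{-1},\qquad \int_{H_\R}\kappa(x)^s\,dx=O(s^{-m})\quad(s\to\infty).
\end{equation}
The second estimate follows from Laplace's method.

We fix a small compact ball $\Omega\subset H_\R^0$ around the identity, and write $dh$ for Haar measure normalised to have mass one on $\Omega$.

\begin{lemma}\label{real estimates}
Let $A,\eta>0$. There are $s_0=s_0(A,\eta)$ and $C_1=C_1(A)$ such that for $s\ge s_0$ we have
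\begin{align}
\int_\Omega\kappa(h^{-1}xh)^s\,dh&\le\eta\,\varepsilon(x)^{-1}\|x\|^{-A-1} &&(x\in H_\R,\ x\ne\pm1),\label{diag}\\
\int_\Omega\kappa(h'^{-1}xh)^s\,dh'&\le C_1s^{-m}\|x\|^{-A} &&(x\in H_\R,\ h\in\Omega).\label{offdiag}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{kappa} we have $\kappa(h'^{-1}xh)\le C\|x\|^{-1}$ for $h,h'\in\Omega$, with an absolute constant $C\ge2$. Writing $\kappa^s=\kappa^A\kappa^{s-A}$ and integrating the second factor gives \eqref{offdiag}.

For \eqref{diag} put $R=C^2$. If $\|x\|\ge R$, the left side is at most $\|x\|^{-s/2}$ and the right side is at least $\frac\eta2\|x\|^{-A-2}$. This suffices for large $s$. If $\|x\|\le R$ and $\varepsilon(x)\le\eta R^{-A-1}$, the right side is at least $1$.

The remaining $x$ lie in a compact set which does not contain $\pm1$. For such $x$, the set of $h$ with $h^{-1}xh\in\U(k)$ has measure zero. Otherwise, by analyticity, $x$ would lie in a normal subgroup of $H^0_\R$ contained in $\U(k)$. This is impossible, because $H_\R^0$ has simple Lie algebra and centre $\{\pm1\}$. So the left side of \eqref{diag} decreases to zero as $s\to\infty$. By Dini's theorem it does so uniformly on the compact set.
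\end{proof}

\subsection{Adelic Norms}\label{norms}
Let $W$ be an $F$-vector space with a non-degenerate symmetric or alternating form. At a finite place, a norm on $W_v$ means an ultrametric norm with arbitrary real values. The form associates to a norm $\beta$ its dual norm $\beta^*$.

Any two norms $\beta,\beta'$ have a common orthogonal basis $(e_i)$, see \cite{GI}. Their \emph{mean} is the norm for which this basis is orthogonal with lengths $(\beta(e_i)\beta'(e_i))^{1/2}$. In orthogonal bases, an operator norm is the maximum of the weighted matrix entries. Hence an operator of norm at most $M$ for both $\beta$ and $\beta'$ has norm at most $M$ for their mean. Applying this observation to the identity map, written in two bases, shows that the mean is independent of the basis. Taking means commutes with duality, so the mean of $\beta$ and $\beta^*$ is self-dual.

An \emph{adelic norm} consists of norms at all places, Euclidean at the real places and given by one global lattice at almost all finite places. For a subspace $U$ with basis $u_1,\dots,u_l$ put
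\[
\mu(U)=\sum_v\log\|u_1\wedge\dots\wedge u_l\|_v .
\]
We use the following standard facts \cite{Stuhler,Grayson,Gaudron}. The function $\mu$ is additive for subspaces and quotients, and
\[
\mu(U+U')+\mu(U\cap U')\le\mu(U)+\mu(U').
\]
Only finitely many $U$ have $\mu(U)$ below a given bound. If all the local norms are self-dual, then $\mu(W)=0$ and $\mu(U^\perp)=\mu(U)$.

\section{The Setting}

From now on $n$ exceeds a sufficiently large absolute constant, and $\Gamma\subset G$ is a lattice. By arithmeticity there are a totally real field $F$ of degree $d$, a real place $v_1$, and a simply connected absolutely almost simple $F$-group $\Gs$ with the following properties. The group $\Gs(F_{v_1})$ covers $G$, the groups $\Gs(F_v)$ at the other real places are compact, and $\Gamma$ is an arithmetic subgroup of the $F$-points of the adjoint group; for the last assertion see \cite[Section~1]{BP}.

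By the classification of classical groups \cite[Chapter~2]{PR}, $\Gs$ is the simply connected cover of the identity component of an isometry group $\U(V)$. Here $V$ is a module over a quaternion algebra $B$, possibly split. Its form is skew-Hermitian in types $B$ and $D$, and Hermitian in type $C$. As a module, $V=B^n\oplus V'$. We have $V'=0$, except in type $B$, where $B$ is split and $V'$ is its simple module.

Every element of $\Gamma$ is the class $[\delta]$ of a similitude $\delta$ of $V$, which is unique up to $F^\times$. Its multiplier $\nu(\delta)$ is totally positive, because $[\delta]$ lies in the identity component at every real place. We let $\Gamma_1$ be the kernel of
\[
\nu\colon\Gamma\to F^\times/F^{\times2}.
\]
Since $\Gamma$ is finitely generated, $\Gamma_1$ has finite index. Its elements are represented by isometries.

\subsection{The Dual Group}
Let $W=B^k$ with the form $\sum_j\bar w_jtw'_j$. In types $B$ and $D$ we take $t=1$. In type $C$ we take a pure quaternion $t$ with $t^2$ totally negative. Put $H=\U(W)$. At each real place we identify $W_v$ with one of the models of Section \ref{real groups}. The groups $\U(V)$ and $H$ form a dual pair in $\Sp(\W)$, where $\W=V\otimes_BW$. At $v_1$ this pair is, in the order of our first table,
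\begin{equation}\label{pairs}
\begin{gathered}
(\Or(p,q),\Sp(2k,\R)),\qquad(\Sp(p,q),\Or^*(2k)),\\
(\Sp(2n,\R),\Or(2k)),\qquad(\Or^*(2n),\Sp(k)).
\end{gathered}
\end{equation}
At the other real places it is one of the first two pairs, with $q=0$.

\begin{lemma}\label{W}
The space $W_v$ is hyperbolic for all finite $v$. If $k=2$, then $W$ is hyperbolic over $F$. Every totally positive element of $F$ is the multiplier of a similitude of $W$.
\end{lemma}

\begin{proof}
Let $t=1$. Then $\langle1,1\rangle$ is hyperbolic whenever $-1$ is a reduced norm. This holds at all finite places. If $k=2$ it holds over $F$ by the Hasse--Schilling theorem, since $B$ then splits at all real places. The same theorem shows that every totally positive element is the reduced norm of some $b\in B$. Left multiplication by $b$ is the required similitude.

Now let $t$ be pure and put $E=F(t)$. The Hermitian form $\langle1,1,1,1\rangle$ over $E_v$ has trivial discriminant, so it is hyperbolic for finite $v$. The same follows for $W_v$. A totally positive element of $F$ is a sum of four squares. It is therefore the multiplier of a similitude of the quadratic form $\langle1,1,1,1\rangle$ over $F$, and the same matrix is a similitude of $W$.
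\end{proof}

The next lemma ensures that our lifts are invariant under $\Gamma_1$, and not merely invariant up to a character.

\begin{lemma}\label{splitting}
The projective action of $\U(V)(\A)$ on $\mathcal S$ lifts to a unitary representation, again denoted $\omega$, with two properties. The group $\U(V)(F)$ preserves $\Theta$. Whenever $W_v$ is hyperbolic, $\U(V_v)$ acts linearly in the Schr\"odinger model $\mathcal S(V_v^{k/2})$.
\end{lemma}

\begin{proof}
For $k=2$ we use the global Schr\"odinger model. For $k=4$ write $W=W_1^{\oplus4}$, and let $\omega_1$ be the Weil representation attached to $V\otimes_BW_1$. Its even tensor powers factor through $\U(V)(\A)$, and we take $\omega=\omega_1^{\otimes4}$. This has the first property.

If $W_v$ is hyperbolic, then $\omega$ differs from the linear action by a character of $\U(V_v)$. In type $C$ this group has no non-trivial characters. In type $D$ its characters are quadratic, and $(W_1^{\oplus2})_v$ is already hyperbolic. So $\omega_1^{\otimes2}$ is linear up to a quadratic character, and its tensor square is linear.
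\end{proof}

\subsection{Kernel Functions}
A tilde denotes the inverse image in the metaplectic group. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Cartan decomposition. For the first pair in \eqref{pairs}, the vector below is a component of the Kudla--Millson form \cite{KM}.

\begin{proposition}\label{kernel}
For each real place $v$ there are a unit Schwartz vector $\Phi_v$ and a normalised diagonal matrix coefficient $a_v$ of an irreducible square integrable representation $\sigma_v$ of $\widetilde H(F_v)$ such that:
\begin{enumerate}
\item $|a_v|=\kappa^{s_v}$ with $s_v\ge n/2$, and $\langle\omega(x)\Phi_v,\Phi_v\rangle=a_v(x)\kappa(x)^{j_v}$ with $j_v\ge0$.
\item For $v\neq v_1$ the group $\Gs(F_v)$ fixes $\Phi_v$. The vector $\Phi_{v_1}$ is a highest weight vector of a non-trivial $K$-type $\tau\subset\bigwedge^r\mathfrak p_\C$. For every real $v$, the element $-1\in\U(V_v)$ fixes $\Phi_v$.
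\item The Casimir element of $\mathfrak g$ acts in $\omega$ as a central element $z$ of the enveloping algebra of $H(F_{v_1})$ with $\sigma_{v_1}(z)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use the description of joint harmonics for dual pairs with one compact member \cite{KV,Howe}. Depending on $\psi_v$ and on the signs of the forms, all weights at a given place may have to be replaced by their duals. This does not affect the assertions.

\emph{The first two pairs.} Here $\omega$ is the tensor product of the Weil representations for the definite parts of $V_v$, of sizes $p$ and $q$. In the Fock model, let $\Phi_v$ be a power of the leading $k\times k$ minor in isotropic coordinates on the first part, tensored with the vacuum on the second part. The power is $q$ for $\Or(p,q)$ and $2q$ for $\Sp(p,q)$. Put
\[
(s,l)=\left(\tfrac{p+q}2,\tfrac q2\right),\quad\text{respectively}\quad (s,l)=(p+q,q).
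\]
For $\widetilde H(F_v)$, the first factor is a lowest weight vector of weight $\det^{s+l}$ and the second is a highest weight vector of weight $\det^{-l}$.

In a unitary lowest weight module, the coefficient of a lowest weight vector of weight $\det^u$ is $\overline{\det\alpha(x)}{}^{\,-u}$. Hence (1) holds with $j_v=2l$, if $\sigma_v$ is the holomorphic discrete series of lowest weight $\det^s$ and $a_v$ is the coefficient of its lowest weight vector.

If $q=0$, then $\Phi_v$ is the vacuum and is fixed by $\Gs(F_v)$. In general it has highest weight $(q,\dots,q,0,\dots,0)$ for $\SO(p)$, respectively $(2q,\dots,2q,0,\dots,0)$ for $\Sp(p)$, with $k$ non-zero entries. It is fixed by the other compact factor. Now $\mathfrak p_\C$ is $\C^p\otimes\C^q$, respectively $\C^{2p}\otimes\C^{2q}$. Tensor the first $k$ weight vectors of the left factor with a basis of the right factor, and take the wedge product of all these vectors. The result is a highest weight vector of the required weight. Its degree is $kq$, respectively $2kq$, and this equals $r$.

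\emph{The last two pairs.} The Fock space consists of the polynomials on $\C^n\otimes\C^{2k}$. Let $\Phi_v$ be the $s$-th power of the leading $k\times k$ minor in isotropic coordinates, where
\[
s=n-k+1\ \text{ for }\Or(2k),\qquad s=n-k-1\ \text{ for }\Sp(k).
\]
It is a vector of highest weight $(s,\dots,s)$ in an irreducible representation $\sigma_v$ of the compact group. So (1) holds with $j_v=0$.

For $\U(n)$ it has highest weight $(s+k,\dots,s+k,k,\dots,k)$, with $k$ entries equal to $s+k$. This weight is the sum of the non-compact roots $e_i+e_j$ with $i\le k$ and $i\le j$, respectively $i<j$. The wedge product of the corresponding root vectors is a highest weight vector of degree $kn-k(k-1)/2$, respectively $kn-k(k+1)/2$. Again this equals $r$.

\emph{The element $-1$.} If $\U(V_v)$ is an orthogonal group $\Or(p,q)$, its action is linear and $\Phi_v$ is an even function. In the other cases $-1$ comes from the centre of $\Gs(F_v)$, which acts trivially on the $K$-type just described. This completes the proof of (2).

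\emph{The Casimir element.} In the four cases the infinitesimal character of $\sigma_{v_1}$ is
\begin{gather*}
(s-1,\dots,s-k),\qquad (s,\dots,s-k+1),\\ (s+k-1,\dots,s),\qquad (s+k,\dots,s+1).
\end{gather*}
In each case these are the first $k$ coordinates of the half sum $\rho_{\mathfrak g}$ of the positive roots. By Przebinda's theorem \cite{Przebinda}, the Casimir element acts as a central element $z$ for $H$, and the resulting correspondence of infinitesimal characters appends the last $n-k$ coordinates of $\rho_{\mathfrak g}$. So $\sigma_{v_1}(z)$ is the Casimir eigenvalue of the trivial representation, which is zero.
\end{proof}

We put $H_\infty=H(F\otimes_\Q\R)$, $\Phi_\infty=\bigotimes_v\Phi_v$ and $a=\prod_va_v$. The function $a$ is integrable, and we set
\[
\Psi=\int_{H_\infty}\overline{a(x)}\,\omega(x)\Phi_\infty\,dx
\]
in the Hilbert space of $\omega_\infty$. By Proposition \ref{kernel}(1) we have $\langle\Psi,\Phi_\infty\rangle>0$. Together with the Schur orthogonality relations this gives
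\begin{equation}\label{Psi}
\Psi\ne0,\qquad\langle\omega(x)\Psi,\Psi\rangle=a(x)\|\Psi\|^2 .
\end{equation}

At the finite places we choose a unit vector $\varphi=\bigotimes_v\varphi_v$ as follows. At almost all $v$ it is the standard unramified vector. At the remaining places it is the normalised characteristic function of a lattice in $V_v^{k/2}$ stable under the isometries representing $\Gamma_1$. By Lemma \ref{splitting} these isometries fix $\varphi$. Each $\varphi_v$ is an eigenvector for a self-dual lattice $\Lat_v\subset\W_v$, which they also preserve. For almost all $v$, the lattice $\Lat_v$ is the completion of a fixed global lattice.

\section{Heights}

Let
\[
\Lambda=\{\delta\otimes\gamma\ :\ [\delta]\in\Gamma,\ \gamma\text{ a similitude of }W,\ \nu(\delta)\nu(\gamma)=1\}\subset\Sp(\W)(F).
\]
By Lemma \ref{W} this group maps onto $\Gamma$. Let $\Delta$ be its image in the group of similitudes of $W$ modulo $F^\times$. Then $\Delta$ contains $H(F)/\{\pm1\}$ with quotient $\Gamma/\Gamma_1$.

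For $\lambda\in\Lambda$ with image $\gamma\in\Delta$ we define
\[
\ell_v(\gamma)=\log[\Lat_v:\Lat_v\cap\lambda\Lat_v],\qquad \ell(\gamma)=\sum_{v<\infty}\ell_v(\gamma).
\]
This depends only on $\gamma$, since the kernel of $\Lambda\to\Delta$ preserves $\Lat_v$. We have
\[
\ell_v(\gamma\gamma')\le\ell_v(\gamma)+\ell_v(\gamma'),\qquad \ell_v(\gamma^{-1})=\ell_v(\gamma).
\]
Lemma \ref{overlap} gives
\begin{equation}\label{finite decay}
|\langle\omega_f(\lambda)\varphi,\varphi\rangle|\le e^{-\ell(\gamma)/2}.
\end{equation}

\subsection{The Finite Places}
We regard $W$ as an $F$-vector space, equipped with the reduced trace of its form. The point of the next lemma is that its conclusion contains no constant depending on $v$.

\begin{lemma}\label{finite norms}
There are self-dual norms on the spaces $W_v$, $v<\infty$, almost all given by a global lattice, whose operator norms satisfy
\begin{equation}\label{lipschitz}
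|\nu(\gamma)|_v^{-1/2}\|\gamma\|_v\le e^{\ell_v(\gamma)/n}\qquad(\gamma\in\Delta).
\end{equation}
\end{lemma}

\begin{proof}
Fix a lattice $M\subset W$, with associated norms $|\cdot|_{M,v}$. We first show that
\begin{equation}\label{coarse}
|\nu(\gamma)|_v^{-1/2}\|\gamma\|_{M,v}\le c_v\,e^{\ell_v(\gamma)/n},
\end{equation}
where $c_v$ is independent of $\gamma$ and equals $1$ for almost all $v$.

The decomposition $V=B^n\oplus V'$ gives $\W=W^n\oplus W'$, compatibly with the operators $1\otimes\gamma$. Choose a lattice $M'\subset W'$ and put $\Lat'=M^n\oplus M'$. The group $\Gamma$ is relatively compact in the adjoint group over $F_v$. After rescaling by $F_v^\times$, we may therefore write each $\lambda$ as $\delta\otimes\gamma$ with $\delta$ in a fixed compact subset of $\operatorname{GL}(V_v)$. Then $\log|\nu(\gamma)|_v$ is bounded, and $(\delta\otimes1)\Lat_v$ belongs to a finite set of lattices. Hence
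\begin{align*}
\ell_v(\gamma)=\log[\lambda\Lat_v+\Lat_v:\Lat_v]
&\ge\log[(1\otimes\gamma)\Lat'_v+\Lat'_v:\Lat'_v]-O(1)\\
&\ge n\log[\gamma M_v+M_v:M_v]-O(1)\\
&\ge n\log\|\gamma\|_{M,v}-O(1).
\end{align*}
For almost all $v$ we have $\Lat_v=\Lat'_v$. As $\Gamma$ is finitely generated, for almost all $v$ we can also choose every $\delta$ to preserve $\Lat_v$ and to have unit multiplier. At these places there is no error term. This proves \eqref{coarse}.

Now put
\[
\beta_v(w)=\sup_{\gamma\in\Delta}\ e^{-\ell_v(\gamma)/n}\,|\nu(\gamma)|_v^{-1/2}\,|\gamma w|_{M,v}.
\]
By \eqref{coarse} this is a norm lying between $|\cdot|_{M,v}$ and $c_v|\cdot|_{M,v}$. It satisfies \eqref{lipschitz} because $\ell_v$ is subadditive. The adjoint of $\gamma$ is $\nu(\gamma)\gamma^{-1}$ and $\ell_v$ is symmetric, so $\beta_v^*$ satisfies \eqref{lipschitz} as well. By Section \ref{norms}, the mean of $\beta_v$ and $\beta_v^*$ has all the required properties.
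\end{proof}

\subsection{A Semistable Base Point}
For $h_0\in H_\infty$ we complete these norms to a self-dual adelic norm, using the Euclidean norm of $h_{0,v}^{-1}w$ at a real place $v$.

\begin{lemma}\label{semistable}
One can choose $h_0$ so that $\prod_v\|T\|_v\ge1$ for every non-zero $B$-linear endomorphism $T$ of $W$.
\end{lemma}

\begin{proof}
Start with $h_0=1$. The $B$-submodules of $W$ are closed under sums, intersections and $U\mapsto U^\perp$. By the facts recalled in Section \ref{norms}, there is a unique Harder--Narasimhan filtration by submodules,
\[
0=U_0\subset U_1\subset\dots\subset U_l=W .
\]
Its slopes $\mu_i=\mu(U_i/U_{i-1})/\dim_F(U_i/U_{i-1})$ increase strictly, and each submodule $N$ of $U_i/U_{i-1}$ has $\mu(N)\ge\mu_i\dim_FN$. Uniqueness and self-duality give $U_i^\perp=U_{l-i}$ and $\mu_i=-\mu_{l+1-i}$.

At $v_1$, let $W_i$ be the Euclidean orthogonal complement of $U_{i-1}$ in $U_i$. With $J$ as in Section \ref{real groups}, we have $W_i=U_i\cap JU_{l+1-i}$. So $W_i$ is a submodule and $JW_i=W_{l+1-i}$. Thus the form pairs $W_i$ only with $W_{l+1-i}$. The map which multiplies each $W_i$ by $e^{\mu_i}$ therefore lies in $H(F_{v_1})$. We take this map for $h_0$, with component $1$ at the other real places.

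For the new norm, every submodule of every $U_i/U_{i-1}$ has $\mu\ge0$. For an arbitrary submodule $U$, the injections
\[
(U\cap U_i)/(U\cap U_{i-1})\longrightarrow U_i/U_{i-1}
\]
do not increase norms. By additivity it follows that $\mu(U)\ge0$.

Finally, $T$ induces an isomorphism $W/\ker T\to\operatorname{im}T$. Taking determinants and using $\mu(W)=0$, we obtain
\[
\dim_F(\operatorname{im}T)\sum_v\log\|T\|_v\ \ge\ \mu(\operatorname{im}T)+\mu(\ker T)\ \ge\ 0.\qedhere
\]
\end{proof}

We fix such an $h_0$. For $\gamma\in\Delta$ and real $v$ we put
\[
\gamma_v=\nu(\gamma)_v^{-1/2}\,h_{0,v}^{-1}\,\gamma\,h_{0,v}\in H(F_v)/\{\pm1\},
\]
and we define
\[
\hgt(\gamma)=\frac{\ell(\gamma)}n+\sum_{v\mid\infty}\log\|\gamma_v\| .
\]
This function is non-negative, subadditive and invariant under inversion.

\begin{lemma}\label{liouville}
For $\gamma\in\Delta$, $\gamma\ne1$, we have
\[
\prod_{v\mid\infty}\varepsilon(\gamma_v)\ \ge\ 2^{-d}e^{-2\ell(\gamma)/n}\prod_{v\mid\infty}\|\gamma_v\|^{-1}\ \ge\ 2^{-d}e^{-2\hgt(\gamma)}.
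\]
\end{lemma}

\begin{proof}
Let $T=\nu(\gamma)^{-1}\gamma^2-1$. If $T=0$, then every $\gamma_v$ is an involution different from $\pm1$, and so $\varepsilon(\gamma_v)\ge2$. If $T\neq0$, we apply Lemma \ref{semistable}. At a finite place, \eqref{lipschitz} gives $\|T\|_v\le e^{2\ell_v(\gamma)/n}$. At a real place we have
\[
\|T\|_v=\|(\gamma_v-1)(\gamma_v+1)\|\le2\|\gamma_v\|\,\varepsilon(\gamma_v).\qedhere
\]
\end{proof}

\subsection{Counting}
The following box argument is of the kind used to count points of bounded height uniformly in the field; compare \cite{LM}.

\begin{proposition}\label{count}
There are absolute constants $A$ and $C_0\geq 1$ such that
\[
\sum_{\gamma\in\Delta}e^{-A\hgt(\gamma)}\le C_0^{\,d}.
\]
\end{proposition}

\begin{proof}
For an integer $u\ge1$, let $N(u)$ be the number of $\gamma$ with $\hgt(\gamma)\le ud$. Put $\eta=e^{-5u}/3$. At each real place, divide the space $\operatorname{End}_\R(W_v)$, of dimension $16k^2$, into congruent cubes of diameter $\eta$ in the operator norm. Choose a sign for each $\gamma_v$, and assign to $\gamma$ the $d$-tuple of cubes containing these matrices.

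Suppose that two distinct elements $\gamma,\gamma'$ counted by $N(u)$ have the same tuple. Then $\varepsilon(\gamma_v^{-1}\gamma'_v)\le\eta\|\gamma_v\|$ for all real $v$, and $\hgt(\gamma^{-1}\gamma')\le2ud$. Lemma \ref{liouville} gives $\eta^de^{ud}\ge2^{-d}e^{-4ud}$, which is false. So the assignment is injective.

The integers $j_v=\lceil\log\|\gamma_v\|\rceil$ are non-negative and have sum at most $(u+1)d$. There are at most $2^{(u+2)d}$ such tuples $(j_v)$. For each of them the number of possible tuples of cubes is at most $\prod_v(Ce^{j_v}/\eta)^{16k^2}$, with $C$ absolute. Hence $N(u)\le e^{C'ud}$ with $C'$ absolute. For $A=2C'+1$ the sum in question is at most
\[
N(1)+\sum_{u\ge1}N(u+1)e^{-Aud}\le e^{C'd}+\sum_{u\ge1}e^{-ud}.\qedhere
\]
\end{proof}

We fix $A$ and $C_0$, and assume from now on that $n$ is large compared with $A$. In particular $n\ge2A+4$.

\section{The Theta Lift}

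Let $\phi\in\mathcal S_f$. Choose a discrete subgroup $\Sigma\subset\widetilde H_\infty$ which projects isomorphically onto an arithmetic subgroup of $H(F)$, and such that
\[
\omega(\gamma)(\Phi\otimes\phi)=(\omega(\sigma)\Phi)\otimes\phi\qquad(\Phi\in\mathcal S_\infty)
\]
whenever $\sigma\in\Sigma$ lies over $\gamma$. Such groups exist because $\phi$ has open stabiliser, and any two are commensurable. For $h\in\widetilde H_\infty$ let
\[
P_h(x)=\sum_{\sigma\in\Sigma}a(h^{-1}\sigma x).
\]
This is the Poincar\'e series of an integrable discrete series coefficient. It is therefore a cusp form, and in particular it decreases rapidly \cite{Borel}.

\begin{definition}
For $g\in G$ we set
\[
\theta_{h,\phi}(g)=\int_{\Sigma\backslash H_\infty}\Theta\big(\omega(g)\omega(x)\Phi_\infty\otimes\phi\big)\,\overline{P_h(x)}\,dx .
\]
\end{definition}

Here $g$ is lifted to $\Gs(F_{v_1})$; by Proposition \ref{kernel}(2) the choice of lift does not matter. The integrand descends from $\widetilde H_\infty$ to $H_\infty$. The integral is unchanged when $\Sigma$ is replaced by a subgroup of finite index, so it is independent of $\Sigma$.

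Let $\lambda=\delta\otimes\gamma\in\Lambda$. At each real place, $\nu(\delta)^{-1/2}\delta$ lies in the image of $\Gs(F_v)$ up to sign. We can therefore factor
\begin{equation}\label{factor}
\omega(\lambda)=\omega(u)\omega(\tilde\gamma)\otimes\omega_f(\lambda).
\end{equation}
Here $u\in\Gs(F\otimes\R)$ lies over $[\delta]$, and $\tilde\gamma\in\widetilde H_\infty$ lies over $\pm\nu(\gamma)^{-1/2}\gamma$ at each real place. A scalar of absolute value one has been absorbed into $\omega_f(\lambda)$.

\begin{lemma}\label{transformation}
\begin{enumerate}
\item The function $\theta_{h,\phi}$ is annihilated by the Casimir element. Under right translation it is zero or a highest weight vector of type $\tau$.
\item With the notation of \eqref{factor}, $\theta_{h,\phi}([\delta]^{-1}g)=\theta_{\tilde\gamma h,\,\omega_f(\lambda)\phi}(g)$.
\item The function $\theta_{h,\varphi}$ is left invariant under $\Gamma_1$.
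\end{enumerate}
\end{lemma}

\begin{proof}
The $K$-type is that of $\Phi_{v_1}$. By Proposition \ref{kernel}(3) we may replace the Casimir element by $z$. We then integrate by parts, which is permitted because $P_h$ and its derivatives decrease rapidly. Since $P_h$ has the infinitesimal character of $\sigma_{v_1}$, the result is zero. This proves (1).

The invariance of $\Theta$ under $\omega(\lambda)$ gives
\[
\Theta\big(\omega([\delta]^{-1}g)\omega(x)\Phi_\infty\otimes\phi\big)=\Theta\big(\omega(g)\omega(\tilde\gamma x)\Phi_\infty\otimes\omega_f(\lambda)\phi\big).
\]
The group $\tilde\gamma\Sigma\tilde\gamma^{-1}$ is an admissible choice for $\omega_f(\lambda)\phi$. Substituting $y=\tilde\gamma x$ proves (2).

For (3), let $\delta$ be an isometry and use the action of Lemma \ref{splitting}. It preserves $\Theta$ and fixes $\varphi$. By Proposition \ref{kernel}(2), the signs and the compact factors act trivially on $\Phi_\infty$. So the theta kernel itself is invariant under $[\delta]$.
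\end{proof}

\subsection{The Inner Product}
Inner products of functions on finite volume quotients of $G$ are taken with respect to the invariant probability measure. They are then unchanged on passing to a finite cover. The next result is the inner product formula of Rallis \cite{Rallis,Li}. We go through the argument because we need it on a single connected component.

\begin{proposition}\label{rallis}
Let $\phi=\omega_f(\lambda)\varphi$ with $\lambda\in\Lambda$. The functions $\theta_{h,\phi}$ are square integrable, and
\[
(\theta_{h,\phi},\theta_{h',\varphi})=\sum_{\gamma\in H(F)}\big\langle\omega(\gamma)(\omega(h)\Psi\otimes\phi),\ \omega(h')\Psi\otimes\varphi\big\rangle .
\]
\end{proposition}

\begin{proof}
By strong approximation we may compute the inner product on $[\Gs]=\Gs(F)\backslash\Gs(\A)$. By \eqref{poisson}, the product $\Theta(\omega(g)\Phi)\overline{\Theta(\omega(g)\Phi')}$ is a theta series on $\W\cong V^k$, on which $g$ acts linearly.

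We use Weil's form of the Siegel--Weil formula \cite[Th\'eor\`eme~5]{Weil}, whose convergence conditions hold because $n$ is large and $k\le4$. It identifies the integral of the theta series against a probability measure on the adelic quotient of $\U(V)$ with the Siegel Eisenstein series. Besides convergence, it requires a place $v$ at which $V_v$ has totally isotropic $k$-frames, and invariance of the measure under a subgroup of $\U(V_v)$ that is transitive on the $k$-frames with any given Gram matrix.

The measure coming from $[\Gs]$ has this property at every finite place where $\Gs$ splits. Indeed, $\U(V_v)$ is transitive by Witt's theorem. The stabiliser of a frame contains the isometry group of a non-degenerate subspace of large dimension. It therefore realises all determinants and spinor norms, and so $\Gs(F_v)$ is transitive too. We obtain
\begin{equation}\label{SW}
\int_{[\Gs]}\Theta(\omega(g)\Phi)\overline{\Theta(\omega(g)\Phi')}\,dg=\sum_YE_Y(\Phi,\Phi').
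\end{equation}
Here $Y$ runs over the Lagrangian submodules of $W\oplus W^-$, where $W^-$ carries the negative form. The functional $E_Y$ is the translate of $\langle\Phi,\Phi'\rangle$ by a rational isometry relating $Y$ to the diagonal. If $Y$ is the graph of $\gamma\in H(F)$, then $E_Y(\Phi,\Phi')=\langle\omega(\gamma)\Phi,\Phi'\rangle$.

Take $\Phi=\omega(x)\Phi_\infty\otimes\phi$ and $\Phi'=\omega(y)\Phi_\infty\otimes\varphi$. The series \eqref{SW} converges absolutely, and the sum of the absolute values has moderate growth in $x$ and $y$. This proves square integrability, and it allows us to integrate against $\overline{P_h(x)}P_{h'}(y)$ orbit by orbit.

If $Y$ is not a graph, then $U=Y\cap W$ is a non-zero isotropic submodule. The unipotent radical $N_U$ of its stabiliser in $H$ acts trivially on $U^\perp/U$. It therefore preserves $Y$, and acts on it unipotently. So $E_Y$ is left $N_U(F\otimes\R)$-invariant as a function of $x$. These terms contribute zero, because $P_h$ is cuspidal.

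For the remaining terms, \eqref{kappa}, \eqref{finite decay} and Propositions \ref{kernel}(1) and \ref{count} give
\[
\sum_{\gamma\in H(F)}|\langle\omega(\gamma)\Phi,\Phi'\rangle|\ll\prod_{v\mid\infty}(\|x_v\|\,\|y_v\|)^A,
\]
with a constant independent of $x$ and $y$. The function $|a(x)|\prod_v\|x_v\|^A$ is integrable. We may therefore unfold both Poincar\'e series and interchange the sum with the integrals. The two integrals replace $\omega(x)\Phi_\infty$ and $\omega(y)\Phi_\infty$ by $\omega(h)\Psi$ and $\omega(h')\Psi$.
\end{proof}

\section{Non-vanishing}

Let $\Omega_\infty\subset H_\infty$ be the product of the balls $\Omega$ at the real places, with its probability measure. We lift $h_0$ to $\widetilde H_\infty$, and we lift $\Omega_\infty$ continuously. For $h\in\Omega_\infty$ put
\[
f_h(g)=\sum_{[\delta]\in\Gamma/\Gamma_1}\theta_{h_0h,\varphi}([\delta]^{-1}g).
\]
By Lemma \ref{transformation} and Proposition \ref{rallis}, $f_h\in L^2(\Gamma\backslash G)$. We consider the normalised Gram kernel
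\[
\mathcal K(h,h')=\frac{(f_h,f_{h'})}{2\,[\Gamma:\Gamma_1]\,\|\Psi\|^2}.
\]

\begin{lemma}\label{gram}
We have
\[
\big|\mathcal K(h,h')-a(h'^{-1}h)\big|\le\sum_{\substack{\gamma\in\Delta\\ \gamma\ne1}}e^{-\ell(\gamma)/2}\prod_{v\mid\infty}\kappa\big(h_v'^{-1}\gamma_vh_v\big)^{s_v}.
\]
\end{lemma}

\begin{proof}
The group $\Gamma/\Gamma_1$ acts unitarily on $L^2(\Gamma_1\backslash G)$, so
\[
(f_h,f_{h'})=[\Gamma:\Gamma_1]\sum_{[\delta]}\big(\theta_{h_0h,\varphi}([\delta]^{-1}\,\cdot\,),\ \theta_{h_0h',\varphi}\big).
\]
For each coset choose an element $\delta\otimes\gamma_\delta\in\Lambda$, taking $1$ for the trivial coset. Lemma \ref{transformation}(2) and Proposition \ref{rallis} turn the last sum into a sum over pairs $([\delta],\gamma)$ with $\gamma\in H(F)$. The map $([\delta],\gamma)\mapsto\gamma\gamma_\delta$ is two-to-one onto $\Delta$. By \eqref{Psi} and \eqref{finite decay}, a term lying over a non-trivial element of $\Delta$ has absolute value at most $\|\Psi\|^2$ times the corresponding summand in the lemma.

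The two terms over the identity come from $\gamma=\pm1$. The element $-1\in H(F)$ coincides in $\Sp(\W)$ with $-1\in\U(V)(F)$, which fixes $\Phi_\infty\otimes\varphi$. So both terms equal $a(h'^{-1}h)\|\Psi\|^2$.
\end{proof}

\begin{theorem}\label{main}
There are absolute constants $n_0$ and $c>0$ such that $\dim\mathcal H_0^r(\Gamma)\ge(c\,n^m)^d$ for $n\ge n_0$ and every lattice $\Gamma\subset G$.
\end{theorem}

\begin{proof}
Let $\mathcal F$ be the span of the functions $f_h$, $h\in\Omega_\infty$. By Lemma \ref{transformation}(1), each $f\in\mathcal F$ determines a $K$-map $\tau\to C^\infty(\Gamma\backslash G)$ that sends a fixed highest weight vector to $f$. Composing with the orthogonal projection $\bigwedge^r\mathfrak p_\C\to\tau$ gives a square integrable $r$-form on $\Gamma\backslash X$. This form is harmonic by Kuga's lemma \cite[Chapter~II]{BW}. It is orthogonal to the invariant forms because $\tau$ is non-trivial. Thus $\mathcal F$ embeds in $\mathcal H_0^r(\Gamma)$, and we may assume that $\mathcal F$ is finite dimensional.

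The kernel $\mathcal K$ defines a positive semidefinite operator on $L^2(\Omega_\infty)$ of rank at most $\dim\mathcal F$. Hence
\begin{equation}\label{rank}
\dim\mathcal F\cdot\|\mathcal K\|\ge\operatorname{tr}\mathcal K .
\end{equation}
Put $\eta=1/(4C_0)$, and take $n_0$ so large that Lemma \ref{real estimates} applies to all $s\ge n_0/2$.

We first bound the trace. By Lemma \ref{gram}, \eqref{diag} and Lemma \ref{liouville},
\begin{align*}
|\operatorname{tr}\mathcal K-1|
&\le\eta^d\sum_{\gamma\ne1}e^{-\ell(\gamma)/2}\prod_{v\mid\infty}\varepsilon(\gamma_v)^{-1}\|\gamma_v\|^{-A-1}\\
&\le(2\eta)^d\sum_{\gamma\ne1}e^{-(1/2-2/n)\ell(\gamma)}\prod_{v\mid\infty}\|\gamma_v\|^{-A}.
\end{align*}
Since $1/2-2/n\ge A/n$, Proposition \ref{count} bounds this by $(2\eta C_0)^d=2^{-d}$. So $\operatorname{tr}\mathcal K\ge1/2$.

For the norm we use Schur's test. Apply \eqref{offdiag} to all terms in Lemma \ref{gram}, including the identity term. With $s_v\ge n/2$ and Proposition \ref{count} we get
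\begin{align*}
\|\mathcal K\|\le\sup_{h}\int_{\Omega_\infty}|\mathcal K(h,h')|\,dh'
&\le\big(2^mC_1n^{-m}\big)^d\sum_{\gamma\in\Delta}e^{-A\hgt(\gamma)}\\
&\le\big(2^mC_0C_1n^{-m}\big)^d .
\end{align*}
As $m\le10$, the theorem follows from \eqref{rank} with $c=(2^{11}C_0C_1)^{-1}$. All conditions imposed on $n$ involve only $k\le4$ and the finitely many real groups of Section \ref{real groups}. So $n_0$ is absolute.
\end{proof}

\begin{corollary}\label{fake}
Let $n\ge n_0$ and let $\Gamma\subset G$ be cocompact. Then $b_r(\Gamma\backslash X)\ge b_r(X_u)+(c\,n^m)^d$. The first degree in which the Betti numbers of $\Gamma\backslash X$ and $X_u$ differ lies between $\rk_\R G$ and $r$, and $r\le8\rk_\R G$.
\end{corollary}

\begin{proof}
On a compact orbifold the harmonic forms compute the cohomology, and the invariant forms contribute $H^*(X_u,\C)$. So the first assertion follows from Theorem \ref{main}. Below the real rank all classes are invariant, by \cite[Chapters~V and VII]{BW}. In the four rows of the table the real rank is $q$, $q$, $n$ and $\lfloor n/2\rfloor$, which gives $r\le8\rk_\R G$.
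\end{proof}

\end{document}
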